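\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Ca}{\mathfrak C}
\newcommand{\TT}{\mathcal T}
\newcommand{\ia}{\mathsf a}
\newcommand{\jf}{\mathsf f}
\newcommand{\ig}{\mathsf g}
\newcommand{\iw}{\mathsf w}
\newcommand{\sA}{\mathtt A}
\newcommand{\sB}{\mathtt B}
\newcommand{\sC}{\mathtt C}
\newcommand{\Run}{\mathrm{Run}}

\begin{document}

\title{Higher-dimensional Thompson's groups without property A}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Brin's groups $nV$ are finitely presented simple groups of piecewise
dyadic maps of the $n$-dimensional Cantor cube. We prove that for
$n\ge7$ the word metric on $nV$ does not have Yu's property A, so these
groups are not exact. The proof uses no small cancellation theory. We
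also prove that no group $nV$ contains a weakly embedded expander.
\end{abstract}

\maketitle

\section*{Introduction}

The groups $nV$ of Brin \cite{brin1} extend Thompson's group $V=1V$ from
the Cantor set to its $n$-th power. They are simple \cite{brin2} and of
type $F_\infty$ \cite{fmwz}. Burillo and Cleary \cite{bc} began the study
of their word metrics. They placed the length of an element with $N$
carets between $\log N$ and $N\log N$, showed that both bounds are sharp,
and found that $F$, $T$ and $V$ are exponentially distorted in $2V$. Later
work has widened the gap between $V$ and the higher-dimensional groups.
These have coNP-complete word problem \cite{birget} and distorted cyclic
subgroups \cite{cs}, and Sauer and Schesler \cite{ss} have proved that
they have Kazhdan's property (T) when $n$ is large.

We consider one of the weakest regularity conditions on a word metric,
Yu's property A \cite{yu}. It is equivalent to exactness of the reduced
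$C^*$-algebra and to the existence of an amenable action on a compact
space \cite{gk,hr,ozawa}. Amenable, hyperbolic and linear groups all have
it; see \cite{bo}. The groups known to fail it come from two constructions,
due to Gromov \cite{gromov} and Osajda \cite{osajda}. Both use small
cancellation theory to plant a chosen sequence of graphs in a Cayley
graph, and finitely presented examples are then obtained from embedding
theorems \cite{sapir}. As Blufstein, Chepoi, Gui and Osajda observe
\cite{bcgo}, essentially all other groups in the literature have been
expected to have property A. For Thompson's groups the closest result we
know is Fujiwara's theorem that $F$ is not weakly amenable
\cite{fujiwara}, which does not decide exactness.

We prove that $nV$ does not have property A for any $n\ge7$
(Theorem~\ref{main}). Non-exactness thus occurs in a standard family of
simple groups of type $F_\infty$, defined for unrelated reasons. We also
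prove that no group $nV$ contains a weakly embedded expander
(Theorem~\ref{noexp}), so Gromov's mechanism is not the cause. Non-exact
groups without expanders were constructed in \cite{osajda}, by means of
infinite presentations. We do not decide whether $nV$ has property A for
$n\le6$, nor whether $nV$ embeds coarsely in Hilbert space for $n\ge2$.

The proof uses a sequence of finite graphs $X_j$ of lamplighter type. A
vertex of $X_j$ assigns bits to the points of a finite tree-like graph
$B_j$, and some edges display the bit at the base point. A \emph{gate} of
type $j$ is a graph that can be crossed only by displaying inconsistent
bits, so no path of $X_j$ crosses it. We find finitely many elements of
$7V$ whose orbits are trees with gates of every type at bounded intervals
along every branch. This forces a finite cover of each $X_j$ to map to
the Cayley graph. Property A would let us cut these covers into pieces
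with bounded image by deleting few edges. We show instead that some
remaining path always crosses gates of many smaller types, and so
represents a long element.

Several ingredients are borrowed. Machines were encoded in $2V$ by Belk
and Bleak \cite{bb}. The idea of controlling every configuration of a
machine by recursive restarts is due to Hooper \cite{hooper}; see also
Kari and Ollinger \cite{ko}. The link between transience and the
randomness of lamps goes back to Kaimanovich and Vershik \cite{kv}, and
its use for full groups to Juschenko and Monod \cite{jm}. The geometry of
the orbits of $nV$ was exploited by Matte Bon \cite{mb}.

\section{Background on higher-dimensional Thompson's groups}\label{background}

Let $\Ca=\{0,1\}^{\mathbb N}$. A \emph{prefix replacement} is a map
$$
(u_1z_1,\dots,u_nz_n)\longmapsto(v_1z_1,\dots,v_nz_n),
$$
where the $u_i$ and $v_i$ are fixed finite words and the $z_i$ range over
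$\Ca$. The group $nV$ consists of the homeomorphisms of $\Ca^n$ that are
made of finitely many prefix replacements. It acts on the right, and it
embeds in $(n+1)V$.

We think of the coordinates as stacks. We may allow each stack its own
finite alphabet with at least two symbols, and add a finite set of states.
Complete binary prefix codes identify the resulting space of
configurations with $\Ca^n$. A bijection of configurations that inspects
and changes only the state and boundedly many top symbols becomes an
element of $nV$.

Call a point of $\Ca^n$ \emph{generic} if none of its coordinates is
eventually periodic. Join each $z\in\Ca$ to $0z$ and to $1z$. The component
of a sequence that is not eventually periodic is a tree, so the orbit of
a generic point lies in a product of $n$ trees. We measure distance there
by the sum of the tree distances. Each element of $nV$ moves generic
points a bounded distance.

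\begin{lem}\label{finite}
Let $S\subset nV$ be finite and let $r$ be a positive integer. Only
finitely many $g\in nV$ have the following property: for every generic
$z$ there is a word $s_1\cdots s_l$ in $S$ representing $g$ such that all
the points $zs_1\cdots s_i$ are within distance $r$ of $z$.
\end{lem}

{\it Proof:} Choose $C$ so that each element of $S$ inspects only the first
$C$ symbols of each coordinate. Take a block defined by prefixes of
length $r+C$, a generic point $z$ in it, and the word for $z$. By
induction on $i$, the element $s_1\cdots s_i$ acts on the whole block as a
single prefix replacement, and the new prefixes have lengths between $C$
and $2r+C$. So $g$ is described by a table of bounded size. \qed

\medskip

A \emph{dart} of a graph is an edge with a direction. We write $|X|$ for
the number of vertices of $X$.

\begin{defn}
A group $\Gamma$ with finite generating set $S$ has \emph{property A} if
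for every $\varepsilon>0$ there are probability measures $\xi_g$ on
$\Gamma$, for $g\in\Gamma$, supported within a fixed distance of $g$, such
that $\|\xi_g-\xi_{gs}\|_1\le\varepsilon$ for all $g\in\Gamma$ and $s\in S$.
\end{defn}

Property A passes to subgroups \cite[Chapter 5]{bo}. We use it only
through the following standard consequence.

\begin{lem}\label{cut}
Suppose $\Gamma$ has property A, and let $D\ge1$ and $\varepsilon>0$. There
is a number $r$ with the following property. For every finite graph $X$ of
degree at most $D$ and every $1$-Lipschitz map $\varphi:X\to\Gamma$, there
is a set $K$ of edges, containing all but at most $\varepsilon|X|$ darts,
such that vertices joined by a path in $K$ have images at distance at
most $r$.
\end{lem}

{\it Proof:} Take measures $\xi_g$ for $\varepsilon/D$, supported within
distance $r/2$ of $g$. Let $Z$ be a finite set containing the supports of
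all the $\xi_{\varphi(x)}$. As in \cite{kt}, choose independent uniform
points $(z_i,y_i)$ of $Z\times[0,1]$, and assign to $x$ the first $z_i$
with $y_i<\xi_{\varphi(x)}(z_i)$. Adjacent vertices receive different
values with probability at most $\varepsilon/D$. For a suitable outcome,
let $K$ consist of the edges whose ends receive the same value. \qed

\section{Trees with gates}\label{trees}

The construction depends on integers $m,d\ge2$ and on a sequence
$0=t_0<t_1<t_2<\cdots$ with $t_k>k$ for $k\ge1$. They will be chosen in
Section~\ref{crossing}.

Take disjoint sets $M$, $P$ and $R$ with $|M|=m$ and $|P|=|R|=d$. Our
alphabet is
$$
S=M\cup P\cup(R\times\{0,1\}).
$$
The letters outside $M$ are \emph{side letters}. A letter
$(\sigma,c)\in R\times\{0,1\}$ is a \emph{reading letter}, and $c$ is its
\emph{color}. We will build sets on which each letter acts as an
involution. We describe such a set by its labelled edges, with the
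convention that a letter labelling no edge at a vertex fixes that vertex.

Define \emph{instruction words} in the symbols $\ia$, $\jf$,
$\ig_1,\ig_2,\dots$ by
$$
U_0=\ia,\qquad U_{i+1}=U_i\,\mathsf x_i\,U_i,\qquad
\mathsf x_i=\begin{cases}\ig_k&\text{if }i+1=t_k,\\ \jf&\text{otherwise.}\end{cases}
$$
These words are palindromes, and $\ia$ alternates in them with the other
symbols. Put $T_k=U_{t_k}$, and write $T_k^{(q)}=(T_k\jf)^{q-1}T_k$. Then
\begin{equation}\label{recursion}
T_{k+1}=T_k^{(N_k)}\,\ig_{k+1}\,T_k^{(N_k)},\qquad N_k=2^{t_{k+1}-t_k-1}.
\end{equation}

Let $\iw$ be a subword of some $U_i$ that begins and ends with $\ia$. An
\emph{address} for $\iw$ is obtained by replacing each $\ia$ by a letter
of $M$, each $\jf$ by one side letter or by nothing, and each $\ig_k$ by
the sign $\times$, in such a way that no two adjacent letters are equal.
We define three families of finite graphs by simultaneous induction.

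\begin{enumerate}
\item The graph $\TT(\iw)$ has a vertex for each prefix of an address for
$\iw$. The empty prefix is its root. An edge labelled $s\in S$ joins $u$
to $us$ whenever both are prefixes. Whenever $u\times$ is a prefix, with
$\times$ standing for $\ig_k$, we attach a copy of the gate $G_k$ by
identifying its terminals $v_0$ and $v_1$ with $u$ and $u\times$.

\item The graph $B_k$ has a base point $o$. For each $s\in P$, an edge
labelled $s$ joins $o$ to the root of a separate copy of $\TT(U_k)$.

\item The \emph{gate} $G_k$ consists of its \emph{body}
$B_k\times\{0,1\}$, which is two copies of $B_k$, and two \emph{terminals}
$v_0$ and $v_1$. Each reading letter $(\sigma,c)$ labels an edge from $v_i$
to $(o,\,c+i \bmod 2)$, for $i=0,1$.
\end{enumerate}

The induction is well founded because $U_k$ contains $\ig_l$ only when
$t_l\le k$, and then $l<k$. No letter labels two edges at one vertex, so
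each letter acts as an involution. Reading letters fix $o$ in $B_k$.
Exchanging the two copies of $B_k$ is a symmetry of $G_k$ that exchanges
the terminals.

The graph $X_j$ has as vertices the functions $\lambda:B_j\to\{0,1\}$. At
$\lambda$ there is one dart for each $\sigma\in M\cup P\cup R$. Its label
is $s=\sigma$ if $\sigma\notin R$, and $s=(\sigma,\lambda(o))$ if
$\sigma\in R$. It ends at the function $\lambda'$ given by
$\lambda'(bs)=\lambda(b)$. Since reading letters fix $o$, the
$\sigma$-dart at $\lambda'$ has the same label and returns to $\lambda$.
We regard it as the reverse dart. Thus $X_j$ is regular of degree
$D=m+2d$, possibly with loops.

\begin{lem}\label{blocked}
The label of a path in $X_j$ cannot lead from one terminal of $G_j$ to the
other with all intermediate positions in the body.
\end{lem}

{\it Proof:} Suppose the label leaves $v_i$. The first letter has color
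$\lambda(o)$, so it leads to $(o,\lambda(o)+i)$. From then on, as long as
we stay in the body, the current position $(b,c)$ and the current vertex
$\lambda$ of $X_j$ satisfy $c=\lambda(b)+i$. We can leave the body only
by a reading letter when $b=o$. That letter has color $c+i$, so it leads
to $v_i$. \qed

\section{A family of generators}\label{generators}

We now realize the letters of $S$ as involutions in $7V$. Assume that
there is a Turing machine, the \emph{timer}, which runs forever from a
blank tape and gives a signal exactly at its steps $t_1,t_2,\dots$.

We use a machine with seven stacks. One is the \emph{record}, one is a
control stack, two hold the tape of the timer, and three are binary. The
machine runs a recursive procedure $\Run(\sA,\sB,\sC)$. Here
$(\sA,\sB,\sC)$ is an ordering of the binary stacks, which is kept in the
state. The \emph{argument} of a call is the number of consecutive $1$'s on
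top of its first stack.

\begin{enumerate}
\item Execute $\ia$. If the top of $\sA$ is $0$, return.
\item Push $0$ on $\sB$ and on $\sC$, and start a new timer.
\item Pop a $1$ from $\sA$ and advance the timer by one step. Execute
$\ig$ if this step signalled, and $\jf$ if not. If the top of $\sA$ is now
$0$, push $1$ on $\sA$, undo the step of the timer, and go to (4).
Otherwise call $\Run(\sB,\sA,\sC)$, push $1$ on $\sB$, and repeat (3).
\item If the top of $\sB$ is $0$, go to (5). Otherwise pop a $1$ from
$\sB$, call $\Run(\sB,\sA,\sC)$, and push $1$ on $\sA$. Execute $\ig$ if
the last step of the timer signalled, and $\jf$ if not. Undo that step and
repeat (4).
\item Pop the $0$'s from $\sB$ and $\sC$, discard the timer, execute
$\ia$, and return.
\end{enumerate}

To start a new timer we save the state of the old one on the control stack
and push end markers on the two tape stacks. Blank cells are inserted
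above the markers as needed. Each step of the timer is logged on the
control stack so that it can be undone. A signalling step also pushes $1$
on $\sC$, and undoing it pops this $1$. Return addresses are kept on the
control stack, and a return exchanges the roles of the first two binary
stacks back again. If an operation is impossible because a stack shows
the wrong symbol, the machine halts.

To execute $\ia$ is to read a letter of $M$ from an input. To execute $\jf$
is to read a side letter or to do nothing. To execute $\ig$ is to read one
of three further inputs, $\times$, $0$ or $1$. After $\times$ the procedure
continues. After $0$ or $1$ the machine reads a letter of $P$, calls
$\Run(\sC,\sA,\sB)$, and halts when that call returns. The state remembers
the last input. No letter may be read twice in succession, and $\jf$ and
$\ig$ may be executed only when the last input was in $M$.

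A \emph{move} consists of reading one input and carrying out all operations
up to the next point at which an input can be read. A letter of $M$ offered
at an $\jf$ skips the $\jf$ and is used for the next $\ia$. Only boundedly
many operations separate two executed symbols, so a move inspects and
changes boundedly many symbols. Each move also pushes on the record a
single symbol, which encodes the input, the old state and the symbols
inspected. The record is not otherwise used.

We allow all configurations, including those that arise in no proper
computation. Write $\kappa^y$ for the result of the move with input $y$
from $\kappa$, and call it a \emph{child} of $\kappa$. Because of the
record, a configuration has at most one parent. The generic configurations
therefore form a forest. Each of its components has a \emph{height}
function, which increases by one from parent to child.

Let $s\in S$ act by exchanging $\kappa$ and $\kappa^s$ whenever $\kappa^s$
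is defined. If $s=(\sigma,c)$ is a reading letter and $\kappa$ is waiting
at $\ig$, let $s$ also exchange $\kappa$ with $\kappa^c$, and
$\kappa^{1-c}$ with $\kappa^\times$. Let $s$ fix all other configurations.
The rules about the last input make these pairs disjoint. So each $s$ is
an involution in $7V$. Let $\Gamma$ be the subgroup they generate.

\begin{lem}\label{calls}
A call with finite argument $i$ executes the word $U_i$ and restores all
stacks except the record, unless it is abandoned by an input $0$ or $1$.
When it executes $\ig_k$, there are exactly $k$ consecutive $1$'s on top of
$\sC$. If a generic configuration $\kappa$ is waiting at $\ig$ with exactly
$k\ge1$ consecutive $1$'s on top of $\sC$, then $\kappa$, $\kappa^\times$,
$\kappa^0$, $\kappa^1$ and the descendants of the last two span a copy of
$G_k$, with terminals $\kappa$ and $\kappa^\times$.
\end{lem}

{\it Proof:} The first two claims follow by induction on $i$. For $i\ge1$,
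steps (1) to (3) execute
$$
\ia\,\mathsf x_0U_0\,\mathsf x_1U_1\cdots\mathsf x_{i-2}U_{i-2}\,\mathsf x_{i-1}
=U_{i-1}\mathsf x_{i-1},
$$
and steps (4) and (5) execute
$U_{i-2}\mathsf x_{i-2}\cdots U_0\mathsf x_0\,\ia=U_{i-1}$. The symbol
$\mathsf x_l$ is executed when the timer has made $l+1$ steps.

The last claim follows by induction on $k$. After the input $0$ or $1$, the
machine reads a letter of $P$, executes $U_k$ and halts. So the descendants
of $\kappa^0$, together with $\kappa^0$, form a copy of $B_k$, and likewise
for $\kappa^1$. The reading letters join these copies to $\kappa$ and
$\kappa^\times$ as in $G_k$. \qed

\medskip

In the situation of the last claim, we say that the move
$\kappa\to\kappa^\times$ \emph{passes a gate of type $k$}.

\begin{lem}\label{often}
For each $j\ge1$ there is a number $H$ such that every sequence of $H$
consecutive moves, from any generic configuration, passes a gate of type
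$j$.
\end{lem}

{\it Proof:} We say that a call is \emph{new} if it begins during the
sequence, and \emph{old} otherwise. By Lemma~\ref{calls}, a new call with
finite argument returns, or brings the sequence to an end, within a number
of moves bounded in terms of the argument. A new call with argument at least
$t_j$, possibly infinite, runs like a call with argument $t_j$ until it
executes $\ig_j$. There the sequence either passes the gate or enters its
body and ends after boundedly many moves. So it is enough to bound the
length of a sequence in which every new call has argument less than $t_j$.

An old call makes at most $t_j$ new calls in step (3), since their arguments
increase. It makes at most $t_j$ in step (4), since there they decrease. If
it receives an input $0$ or $1$, the sequence ends after one more new call.
So each old call returns, or the sequence ends, after boundedly many moves.

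Suppose an old call returns with $i$ consecutive $1$'s on top of its first
stack. This stack is the second stack of the old call that takes over.
Whether that call resumes in (3) or in (4), it cannot return without
leaving at least $i+1$ consecutive $1$'s on its own first stack. If
$i\ge1$, it must also make a new call with argument at least $i-1$.
Hence at most $t_j+2$ old calls return. \qed

\begin{thm}\label{cover}
For each $j$, the labels of the paths in $X_j$ represent only finitely many
elements of $\Gamma$. Consequently $X_j$ has a finite covering graph $X$,
without loops and with all fibers of the same size, and there is a map
$\varphi:X\to\Gamma$ such that $\varphi(y)=\varphi(x)s$ for every dart from
$x$ to $y$ with label $s$.
\end{thm}

{\it Proof:} Apply the label of a path, letter by letter, to a generic
configuration. Each step fixes the current configuration or takes it to a
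child, its parent or a sibling. Let $\kappa_*$ be a configuration of least
height on the trajectory. The whole trajectory lies among $\kappa_*$, its
siblings and their descendants.

Suppose it contains a configuration $\kappa'$ at least $H$ levels higher
than $\kappa_*$. By Lemma~\ref{often}, one of the last $H$ moves leading to
$\kappa'$ is a move $\kappa\to\kappa^\times$ that passes a gate of type $j$.
The trajectory can enter or leave the set of proper descendants of $\kappa$
only through $\kappa$, and $\kappa_*$ is not in this set. Likewise it can
reach $\kappa'$ from $\kappa$ only through $\kappa^\times$. So some part of
it runs from one terminal to the other through the body of the gate. This
contradicts Lemma~\ref{blocked}.

Thus all trajectories have bounded diameter, and Lemma~\ref{finite} gives
the first claim. Choose a vertex $\lambda_0$ in a component of $X_j$. The
pairs $(\lambda,g)$, where $g$ is represented by the label of a path from
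$\lambda_0$ to $\lambda$, form a finite cover of that component. Put
$\varphi(\lambda,g)=g$. Take enough copies of these covers to make all
fibers the same size, and pass to the bipartite double cover to remove
loops. \qed

\section{Crossing the gates}\label{crossing}

This section does not refer to the machine. It shows that deleting a small
fixed proportion of the edges from a cover of $X_j$ cannot block the gates
of much smaller type.

\begin{defn}
Let $\ell_1,\ell_2,\dots$ be integers, to be chosen below. A
\emph{$k$-crossing} is a word of length at most $\ell_k$ that leads from
$v_0$ to $v_1$ in $G_k$ with all intermediate positions in the body.

Let $\iw$ be an instruction word. A \emph{$\iw$-path} in a labelled graph is
a path divided into \emph{pieces}, one for each symbol of $\iw$. The piece
for $\ia$ is one dart labelled in $M$. The piece for $\jf$ is empty or is one
side dart. The piece for $\ig_k$ is labelled by a $k$-crossing. We require
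that replacing the crossings in the label by $\times$ gives an address for
$\iw$, which we call the address of the path.
\end{defn}

The label of a $\iw$-path leads from the root of $\TT(\iw)$ to its address.
By the symmetry of $G_k$, the reverse of a crossing is a crossing. So when
$\iw$ is a palindrome, the reverse of a $\iw$-path is a $\iw$-path.

\begin{thm}\label{transport}
There are $m$, $d$, $\varepsilon>0$ and a computable function $f$, with
$f(t)\ge t+2$, such that the following holds whenever $t_{k+1}\ge f(t_k)$
for all $k$. Let $X$ be a finite cover of $X_j$, without loops and with all
fibers of the same size. Let $K$ be a set of edges of $X$ containing all but
at most $\varepsilon|X|$ darts. Then $K$ contains a $T_k$-path for every $k$
with $t_k\le j$.
\end{thm}

The proof occupies the rest of the section. All paths will lie in $K$ unless
we say otherwise.

We choose the constants in the following order. Put $\theta=1/40000$ and
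$\eta=\theta^2/100$. Let $L\ge70$ be a large absolute constant, and put
$$
\varepsilon=\frac1{50L},\qquad \delta_k=\frac{2^{-k}}{100L},\qquad
\rho_k=4^{-k}\sqrt{8/m}.
$$
Choose $m$ so large that $\rho_0\le\delta_0/40$. Then $\rho_k\le\delta_k/40$
for all $k$. Next choose $d$ large. The only requirements on $L$ and $d$ are
that $d\ge122$ and that three quantities in Lemma~\ref{entropy} be at most
$\eta$. Each of them is $O(1/L+(m+\log d)/d)$, with an absolute constant.
Finally, let $\ell_{k+1}$ be the least integer with
\begin{equation}\label{ell}
\ell_{k+1}>\frac{8|B_{k+1}|}{\theta}\qquad\text{and}\qquad
\ell_{k+1}>\frac{16}{\theta}\log\frac{12}{\theta\delta_k}.
\end{equation}
Since $t_{k+1}>k+1$, this number is determined by $t_1,\dots,t_k$.

\medskip

We will work with many paths at once. A \emph{weighting} $\mu$ gives a
nonnegative weight to each $\iw$-path, for some fixed $\iw$. We write
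$|\mu|$ for the total weight. We write $\mu(e)$ and $\mu(x)$ for the weight of
the paths that start with the dart $e$ and at the vertex $x$, respectively.
We call $\mu$ \emph{symmetric} if it is invariant under reversal.

Two quantities measure how well $\mu$ is spread among addresses. Let
$\alpha(\mu)$ be $8$ times the largest total weight of paths that have the
same final vertex and the same address. For a position $p$ in $\iw$, a nonempty
path $\tau$ and a partial address $u$, let $\mu(p,\tau,u)$ be the weight of
the paths whose $p$-th piece is $\tau$ and whose earlier pieces have address
$u$. Put
$$
\|\mu\|_{p,\tau}=\Big(\sum_u\mu(p,\tau,u)^2\Big)^{1/2},\qquad
E(\mu)=\sum_{p,\tau}|\tau|\,\|\mu\|_{p,\tau},
$$
where $|\tau|$ is the length of $\tau$. Both $\alpha$ and $E$ are monotone
in $\mu$. Also $E(\mu)$ is at most $|\mu|$ times the greatest length of a
$\iw$-path.

\begin{defn}
A \emph{$k$-system} is a pair $(W,\mu)$, where $W$ is a set of vertices of
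$X$ and $\mu$ is a symmetric weighting of $T_k$-paths with both ends in $W$,
such that $\mu(e)\le1/m$ for every dart $e$ and $\alpha(\mu)\le\rho_k^2$.
For $x\in W$, let $b(x)$ be the proportion of the $2d$ side darts at $x$
that are not in $K$ or end outside $W$. The \emph{value} of the system is
$$
\Phi(W,\mu)=|W|-L\sum_{x\in W}b(x)-4L\sum_{x\in W}(1-\mu(x))-\frac{E(\mu)}{10}.
$$
A $k$-system is \emph{optimal} if it has the largest value among
$k$-systems.
\end{defn}

Optimal systems exist by compactness. Note that $\mu(x)\le1$, since a
$T_k$-path begins with one of $m$ darts. We will show that the optimal value
drops very little from $k$ to $k+1$.

Let $(W,\mu)$ be an optimal $k$-system. The empty system has value $0$, so
$E(\mu)\le10|X|$. For $Z\subset W$, let $\mu^-$ be the restriction of $\mu$
to paths with both ends outside $Z$. Let $\partial_1Z$ be $1/2d$ times the
number of side darts of $K$ from $Z$ to $W\setminus Z$, and let
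$\partial_2Z$ be the weight of the paths from $Z$ to $W\setminus Z$.
Comparing $(W,\mu)$ with $(W\setminus Z,\mu^-)$ gives
\begin{multline}\label{optimal}
L\sum_{x\in Z}b(x)+4L\sum_{x\in Z}(1-\mu(x))+\frac{E(\mu)-E(\mu^-)}{10}\\
\le|Z|+L\,\partial_1Z+4L\,\partial_2Z.
\end{multline}
For $Z=\{x\}$ this yields $4L(1-\mu(x))\le1+L+4L\mu(x)$. Hence
$\mu(x)\ge1/4$ for all $x\in W$.

This bound lets us concatenate weightings without backtracking. At $x\in W$,
arrange the $M$-darts $e$ as arcs of lengths $\mu(e)$ on a circle of length
$\mu(x)$. Rotate a uniform random point by an independent uniform amount in
$[1/m,\,\mu(x)-1/m]$. Let $J(e,e')$ be $\mu(x)$ times the probability that
the point goes from $e$ to $e'$. Then $J$ is symmetric, and
$$
J(e,e)=0,\qquad \sum_{e'}J(e,e')=\mu(e),\qquad J(e,e')\le8\mu(e)\mu(e').
$$

Call a weighting $\nu$ \emph{admissible} if its paths have both ends in $W$,
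and both $\nu$ and its reverse give weight at most $\mu(e)$ to each initial
dart $e$. Let $\nu$ and $\nu'$ be admissible weightings for words $\iw$ and
$\iw'$. We define a weighting $\nu*\nu'$ of $\iw\jf\iw'$-paths in which the
new $\jf$ has an empty piece. Suppose $\gamma$ ends where $\gamma'$ starts,
let $e$ be the reverse of the last dart of $\gamma$, and let $e'$ be the
first dart of $\gamma'$. Give $\gamma\gamma'$ the weight
$$
\nu(\gamma)\,\frac{J(e,e')}{\mu(e)\mu(e')}\,\nu'(\gamma'),
$$
which we take to be $0$ if $\nu(\gamma)\nu'(\gamma')=0$. This product is
associative, admissible and compatible with reversal. Multiplying by $\mu$
on the right leaves the weights of initial darts unchanged. In particular,
multiplying by $\mu$ on either side preserves total weight.

\begin{lem}\label{concat}
For admissible $\nu$ and $\nu'$ we have
$$
\alpha(\nu*\nu')\le\alpha(\nu)\alpha(\nu'),\qquad
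E(\nu*\nu')\le E(\nu)+\sqrt{\alpha(\nu)}\,E(\nu').
$$
\end{lem}

{\it Proof:} Fix $\gamma'$. The paths $\gamma\gamma'$ in which $\gamma$ has a
given address have total weight at most $\alpha(\nu)\nu'(\gamma')$. This gives
the first inequality. Summed over all addresses, they have weight at most
$\nu'(\gamma')$. A sum of squares is at most the largest term times the sum.
So for a position in $\iw'$ we get
$$
\sum_{u}(\nu*\nu')(p,\tau,uu')^2\le\alpha(\nu)\,\nu'(p,\tau,u')^2,
$$
where $u$ runs over the addresses for $\iw$. The positions in $\iw$
contribute at most $E(\nu)$. \qed

\medskip

Writing $\mu^{*h}$ for the $h$-fold product, we obtain
\begin{equation}\label{power}
\alpha(\mu^{*h})\le\rho_k^{2h},\qquad
E(\mu^{*h})\le\frac{E(\mu)}{1-\rho_k}\le E(\mu)+20\rho_k|X|.
\end{equation}

Given a set $A$ of vertices, call a dart \emph{inner} if it is a side dart of
$K$ with both ends in $A$. Let $\mu_A$ be the restriction of $\mu$ to paths
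that start in $A$.

\begin{lem}\label{dense}
There is an absolute constant $C_0$ for which the following holds. Let
$(W,\mu)$ be an optimal $k$-system, and let $q\ge C_0L/\delta_k$ be even. Let
$D_0$ be a set of $M$-darts at vertices of $W$ with total weight
$\mu(D_0)\ge\delta_k|X|$. Then there is a set $A\subset W$ with
$|A|\ge\delta_k|X|/2$ such that:
\begin{itemize}
\item[(i)] every vertex of $A$ is the end of a $T_k^{(q)}$-path whose first
dart is in $D_0$;
\item[(ii)] at most $14d|A|/L$ of the side darts at vertices of $A$ are not
inner;
\item[(iii)] $E(\mu_A)\le60|A|$.
\end{itemize}
\end{lem}

{\it Proof:} For $i\ge1$, say that $x\in W$ is \emph{reached} at time $i$ if
it is the end of a $T_k^{(i)}$-path whose first dart is in $D_0$. The path
need not have positive weight. Let $D_i$ be the set of $M$-darts at vertices
of $W$ that may follow such a path and an $\jf$-piece, whether or not these
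darts lie in $K$. Let $Y_i$ be the set of vertices that have a dart in $D_i$.
Call a vertex \emph{open} at time $i$ if all its $M$-darts are in $D_i$.

If $x$ is reached at time $i$, then $x\in Y_i$, and every vertex of $W$ joined
to $x$ by a side edge of $K$ is open. If $x\in Y_i$ is not open, then exactly
one of its $M$-darts is missing from $D_i$, and all paths reaching $x$ at time
$i$ arrive along that edge. Any $T_k$-path that starts with a dart of
$D_{i-1}$ and ends in $W$ ends at a vertex reached at time $i$.

Let $z_i(x)$ be the $\mu$-weight of the paths that start with a dart of
$D_{i-1}$ and end at $x$. We have $z_i(x)\le\mu(x)$ by symmetry, and
$\sum_{x\in Y_i}z_i(x)=\mu(D_{i-1})$. The weight of $D_i$ at $x\in Y_i$ exceeds
$z_i(x)$ by at least $(\mu(x)-z_i(x))/2$. This is clear if $x$ is open. If not,
it holds because $z_i(x)\le1/m$, the missing dart has weight at most $1/m$, and
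$\mu(x)\ge1/4$. So, with $\Delta_i=\mu(D_i)-\mu(D_{i-1})$,
\begin{equation}\label{gain}
0\le\sum_{x\in Y_i}(\mu(x)-z_i(x))\le2\Delta_i.
\end{equation}
In particular, all but at most $16\Delta_i$ vertices of $Y_i$ are both reached
and open at time $i$.

The sum of the $\Delta_i$ is at most $|X|$. So there is an even $i$ with
$2\le i\le q-2$ for which $\Delta=\Delta_i+\Delta_{i+1}\le3|X|/q$. Put
$Y=Y_i$, $Y'=Y_{i+1}$ and $Z=Y\cup Y'$. Below, $O(\Delta)$ involves only
absolute constants.

A path of $\mu$ that starts in $Y$ and ends outside $Y'$ starts at a vertex that
is not open at time $i$. Such paths have weight $O(\Delta)$. By \eqref{gain},
the paths that end in $Y'$ and start outside $Y$ have weight at most $2\Delta$.
A side dart of $K$ from $Y$ to $W\setminus Y$ starts at a vertex not reached at
time $i$, and similarly for $Y'$ at time $i+1$. Therefore
$$
\partial_1Z+\partial_2Z=O(\Delta),\qquad |Y|\ge\mu(D_i)\ge\delta_k|X|,\qquad
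|Y'|\le4|Y|+8\Delta.
$$

Start with $A$ equal to the set of vertices open at time $i$, and with $A'=Y'$.
We treat these as separate sets even if they overlap. The \emph{deficiency} of
a vertex $x$ in one of them is $\mu(x)$ minus the weight of the paths from $x$
to the other. The total deficiency is $O(\Delta)$. As long as some vertex sends
weight at most $1/m$ to the other set, discard it. Each discard lowers the total
deficiency by at least $1/4-2/m\ge1/8$. So at the end $|Y\setminus A|=O(\Delta)$.

Each remaining vertex has paths to the other set that begin with two different
darts. Hence, if all vertices of one set are open at some time, then all
vertices of the other are reached and open at the next time. Since $q-i$ is
positive and even, this proves (i).

Take $C_0$ large. Then $|A|\ge\delta_k|X|/2$, and \eqref{optimal} gives
$$
L\sum_{x\in Z}b(x)+\frac{E(\mu)-E(\mu^-)}{10}\le5|Y|+O(L\Delta)\le6|A|.
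$$
The side darts at $A$ that are not in $K$ or end outside $W$ therefore number at
most $12d|A|/L$. Any other side dart at $A$ that is not inner either ends in
$Y\setminus A$ or starts at a vertex not reached at time $i$. There are
$O(d\Delta)$ of these, which is at most $2d|A|/L$. This proves (ii).

For (iii), we claim that a path of $\mu_A$ and a path of $\mu^-$ never have the
same nonempty piece $\tau$ in the same position $p$. Otherwise we could follow
the first path through $\tau$ and then continue along the second. This would give
a $T_k$-path from a vertex open at time $i$ to a vertex of $W\setminus Y'$, which
is impossible. So $\|\mu^-\|_{p,\tau}=0$ whenever $\|\mu_A\|_{p,\tau}\ne0$. It
follows that $E(\mu_A)\le E(\mu)-E(\mu^-)\le60|A|$. \qed

\medskip

The next lemma is where the definition of $X_j$ enters. We use Thomson's principle
in the following form \cite[Chapter 2]{lp}. Consider a finite network with
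conductances $w$, and write $w(x)$ for the total conductance at $x$. Suppose there
is a flow of strength $I$ from a set $O$ to a disjoint set $O'$, with energy
$\mathcal E=\sum_e\mathrm{flow}(e)^2/w(e)$, the sum being over edges. Then
$$
\sum_{x\in O}w(x)\,\Pr(\text{the walk from $x$ hits $O'$ before returning to $O$})
\ge\frac{I^2}{\mathcal E}.
$$

\begin{lem}\label{entropy}
Suppose $t_{k+1}\le j$ and $N_k\ge\ell_{k+1}$. Let $(W,\mu)$ be an optimal
$k$-system, and let $A\subset W$ satisfy $|A|\ge\delta_k|X|/2$ and conditions
{\rm(ii)} and {\rm(iii)} of Lemma~\ref{dense}. Then $K$ contains a path from $A$
to $A$ labelled by a $(k+1)$-crossing.
\end{lem}

{\it Proof:} Write $\ell=\ell_{k+1}$. We construct a random walk that stays mostly
in $A$ and often displays bits that it has not displayed before. If there were no
crossing, it would be possible to predict these bits.

\smallskip
{\it The walk.} Let $\omega=\mu_A*\mu^{*(\ell-1)}$. By Lemma~\ref{concat} and
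\eqref{power},
$$
E(\omega)\le60|A|+20\rho_k|X|\le61|A|.
$$
Give the edges of $X$ the conductances $w=w_0+w_1$. Here $w_0$ is $1$ on inner edges
and $0$ elsewhere. To define $w_1(e)$, add $\|\omega\|_{p,\tau}$ once for each pair
$(p,\tau)$ and each occurrence of the edge $e$ in $\tau$. Then $w$ is supported on $K$.
The sum of $w_1$ over all darts is $2E(\omega)\le122|A|$, so the sum of $w$ over all
darts lies between $d|A|$ and $3d|A|$.

Let $\pi$ be the stationary distribution, which is proportional to $w(x)$. Let
$\mathbf Q$ be the law of $\ell$ steps of the walk started from $\pi$. Let $\mathbf P$
be the law of $\ell$ steps of simple random walk on all of $X$, started from the uniform
distribution.

Let $d(x)$ be the number of inner darts at $x$. Call $x$ \emph{regular} if $x\in A$,
$d(x)\ge7d/4$ and $w_1(x)\le d$. At a regular vertex we have $w(x)\le3d$, and the next
step is a reading step with probability at least $1/4$. By (ii), at most $56|A|/L$
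vertices of $A$ have $d(x)<7d/4$. At most $122|A|/d$ vertices have $w_1(x)>d$. So the
vertices that are not regular have $\pi$-measure at most $112/L+366/d$. A step of the
stationary walk fails to be inner with probability at most $122/d$.

Define the \emph{cost} of a dart $e$ at $x$ to be $\max(0,\log(Dw(e)/w(x)))$. If $e$ is
inner and $w_1(e)\le1$, then $w(e)\le2$ and the cost is at most $\log(D/d(x))+w_1(e)$.
Otherwise $w(e)\le2w_1(e)$ and the cost is at most $\log D$. Using (ii) and the inequality
$d(x)\log(D/d(x))\le D-d(x)$, we find that the expected cost of a step is at most
$$
\frac{28}{L}+\frac{2m+244+244\log D}{d}.
$$
We choose $L$ and $d$ so that each of these three bounds is at most $\eta$.

\smallskip
{\it Escape from the base point.} Form a network on $X\times B_j$ by lifting each edge
from $x$ to $y$ with label $s$ to edges from $(x,b)$ to $(y,bs)$, for all $b\in B_j$, with
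the same conductance. We construct a flow out of $X\times\{o\}$. For each inner dart from
$x$ to $y$ with label in $P$, start at $(x,o)$ and follow this dart. Then follow the paths
of $\omega$ that start at $y$, sending along each path its weight.

The word $U_j$ begins with $T_k^{(\ell)}$, because $t_{k+1}\le j$ and $N_k\ge\ell$. So in
the second coordinate these paths run through a copy of $\TT(U_j)$ and end at distance
greater than $\ell$ from $o$. Each initial dart carries $\mu(y)\in[1/4,1]$. By (ii), the
strength of the flow is at least $d|A|/5$.

The initial darts contribute at most $d|A|$ to the energy. Now consider one of the $d$
copies of $\TT(U_j)$, an edge $e$ of $X$, and an occurrence of $e$ in a piece $\tau$ at
position $p$. Different partial addresses $u$ are different vertices of $\TT(U_j)$. Since
letters act bijectively and $e$ is not a loop, they lead to different lifts of this
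occurrence. The lift corresponding to $u$ receives flow at most $\omega(p,\tau,u)$ from it.
By the inequality $(\sum a_i)^2/\sum c_i\le\sum a_i^2/c_i$, the lifts of $e$ in this copy
contribute energy at most
$$
\sum_{\text{occurrences of }e}\ \sum_u\frac{\omega(p,\tau,u)^2}{\|\omega\|_{p,\tau}}=w_1(e).
$$
The total energy is therefore at most $d|A|+dE(\omega)\le62d|A|$.

Let $\mathrm{esc}(x)$ be the probability that the walk from $(x,o)$ does not return to
$X\times\{o\}$ within $\ell$ steps. Thomson's principle gives
\begin{equation}\label{escape}
\sum_x\pi(x)\,\mathrm{esc}(x)\ge\frac{(d|A|/5)^2}{62d|A|\cdot3d|A|}=\frac1{4650}.
\end{equation}

\smallskip
{\it Fresh steps.} Consider a path of length $\ell$ in $X$ with label $s_1\cdots s_\ell$.
Regard each $b\in B_j$ as a particle whose position after $i$ steps is $bs_1\cdots s_i$. If
the path starts above $\lambda\in X_j$, then the color of a reading step is $\lambda(b)$,
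where $b$ is the particle at $o$ when the step is taken. Call a reading step \emph{fresh}
if this particle has not been at $o$ at any earlier time.

Under $\mathbf Q$, given the current vertex $x$, the past is independent of the next step
and is distributed as a walk from $x$ run backwards. The letters are involutions, so tracing
a particle backwards is the same as following this walk in $X\times B_j$. By \eqref{escape},
each step is fresh with probability at least
$$
\frac14\Big(\frac1{4650}-\eta\Big)\ge2\theta.
$$
So with $\mathbf Q$-probability at least $\theta$ there are at least $\theta\ell$ fresh steps.

Let $\mathcal A$ be the set of paths in the support of $\mathbf Q$ that start at a regular
vertex, have at least $\theta\ell$ fresh steps, have at most $\theta\ell/16$ steps that are
not inner, and have total cost at most $\theta\ell/16$. Markov's inequality gives
$$
\mathbf Q(\mathcal A)\ge\theta-\eta-32\eta/\theta\ge\theta/2.
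$$
For each path in $\mathcal A$, the ratio of its $\mathbf Q$-probability to its
$\mathbf P$-probability is at most $(3|X|/|A|)\,e^{\theta\ell/16}$. Hence
\begin{equation}\label{ratio}
\frac\theta2\le\frac6{\delta_k}\,e^{\theta\ell/16}\,\mathbf P(\mathcal A).
\end{equation}

\smallskip
{\it Prediction.} Suppose the lemma is false. Follow the particles of $B_{k+1}$ along the path
in the same way. At a reading step, look at the particle of $B_{k+1}$ that is at $o$. Guess that
the color is that of the last reading step at which the same particle was at $o$. If there was
no such step, guess $0$; this happens at most $|B_{k+1}|$ times. The guess depends only on the
earlier letters.

If there was such a step and the guess is wrong, then the segment of the label from that step to
the present one, both included, is a $(k+1)$-crossing. By assumption, one of these two steps is
not inner. So by \eqref{ell}, a path in $\mathcal A$ has at most
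$$
2\cdot\theta\ell/16+|B_{k+1}|\le\theta\ell/4
$$
wrong guesses.

Under $\mathbf P$, the initial function $\lambda$ is uniform, because the fibers of $X$ have
equal size. It is also independent of the choices in $M\cup P\cup R$ made at each step. Given the
earlier letters, the color of a fresh step is a value of $\lambda$ that has not yet been revealed,
so it is a fair bit. The guesses at successive fresh steps are therefore wrong independently with
probability $1/2$. Hoeffding's inequality, applied to the first $\lceil\theta\ell\rceil$ fresh
steps, gives $\mathbf P(\mathcal A)\le e^{-\theta\ell/8}$. Together with \eqref{ratio}, this
contradicts \eqref{ell}. \qed

\medskip

{\it Proof of Theorem \ref{transport}:} Let $q$ be the least even integer with
$q\ge C_0L/\delta_k$, and put $\iw=T_k^{(q)}\ig_{k+1}T_k^{(q)}$. Let $\Lambda$ be the bound on the
length of a $\iw$-path obtained by giving each piece its greatest allowed length. We require that
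$h=N_k-q$ satisfy
\begin{equation}\label{growth}
h\ge\ell_{k+1}\qquad\text{and}\qquad\rho_k^{h}(\Lambda+60)\le10\rho_k.
\end{equation}
The numbers $q$, $\ell_{k+1}$, $\Lambda$ and $\rho_k$ can be computed from $t_1,\dots,t_k$, and
there are only finitely many such sequences with a given last term. So there is a computable
function $f$, with $f(t)\ge t+2$, such that $t_{k+1}\ge f(t_k)$ implies \eqref{growth}.

Let $\Phi_k$ be the optimal value of a $k$-system. Take $W=X$ and give weight $1/m$ to each $M$-dart
of $K$. This is a $0$-system with $E\le|X|$, so
$$
\Phi_0\ge(1-5L\varepsilon-\tfrac1{10})|X|=\tfrac45|X|.
$$

Now suppose $t_{k+1}\le j$, and let $(W,\mu)$ be an optimal $k$-system. Choose a symmetric admissible
weighting $\nu$ of $\iw$-paths with the largest possible total weight. Let $D_0$ be the set of darts
with $\nu(e)<\mu(e)$.

We claim that $\mu(D_0)<\delta_k|X|$. If not, Lemma~\ref{dense} gives a set $A$, and
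Lemma~\ref{entropy} gives a $(k+1)$-crossing from some $x\in A$ to some $x'\in A$. By (i), both $x$ and
$x'$ are ends of $T_k^{(q)}$-paths whose first darts are in $D_0$. Follow the first of these paths, then
the crossing, and then the second path backwards. The result is a $\iw$-path which, like its reverse,
starts with a dart of $D_0$. We can add a small weight to it and to its reverse, contrary to the choice
of $\nu$. This proves the claim, and it follows that $|\nu|\ge|\mu|-\delta_k|X|$.

Put $\mu'=\mu^{*h}*\nu*\mu^{*h}$. By \eqref{recursion}, this is a symmetric admissible weighting of
$T_{k+1}$-paths, and $|\mu'|=|\nu|$. We have $\alpha(\nu)\le8$ and $E(\nu)\le\Lambda|X|$. So
Lemma~\ref{concat}, \eqref{power} and \eqref{growth} give
$$
\alpha(\mu')\le8\rho_k^{4h}\le\rho_{k+1}^2
$$
and
$$
E(\mu')\le E(\mu)+20\rho_k|X|+\rho_k^h(\Lambda+60)|X|\le E(\mu)+30\rho_k|X|.
$$
Thus $(W,\mu')$ is a $(k+1)$-system, and
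$$
\Phi_{k+1}\ge\Phi_k-(4L\delta_k+3\rho_k)|X|\ge\Phi_k-\frac{2^{-k}}{20}|X|.
$$
Hence $\Phi_k\ge\frac7{10}|X|$ whenever $t_k\le j$. An optimal $k$-system then has $W\ne\emptyset$.
Since $\mu(x)\ge1/4$ on $W$, there is a $T_k$-path in $K$. \qed

\section{Failure of property A}

\begin{thm}\label{main}
For every $n\ge7$, the group $nV$ does not have property A.
\end{thm}

{\it Proof:} Take $m$, $d$, $\varepsilon$ and $f$ from Theorem~\ref{transport}. By the recursion theorem
there is a timer with $t_{k+1}\ge f(t_k)$ for all $k$. After its $k$-th signal it finds $t_k$ by
simulating itself, computes $f(t_k)$, and waits that many steps before signalling again. At the start it
waits $f(0)$ steps. Let $\Gamma\le7V$ be the group built from this timer in Section~\ref{generators},
with generating set $S$. It suffices to show that $\Gamma$ does not have property A.

Suppose it does, and take $r$ from Lemma~\ref{cut} for $D=m+2d$ and $\varepsilon$. Choose $k\ge1$ with
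$2^{t_k}>r$, and put $j=t_k$. Theorem~\ref{cover} gives a cover $X$ of $X_j$ and a $1$-Lipschitz map
$\varphi:X\to\Gamma$. Lemma~\ref{cut} gives a set $K$ of edges, and by Theorem~\ref{transport} there is
a $T_k$-path in $K$. Its label represents an element $g\in\Gamma$ of length at most $r$.

Let $\kappa$ be a generic configuration that is about to begin a call with argument $t_k$, and whose last
input is not in $M$. By Lemma~\ref{calls}, the label of our path leads from $\kappa$ to the descendant
determined by its address. The word $T_k$ contains $2^{t_k}$ copies of $\ia$, so $\kappa g$ is at least
$2^{t_k}$ levels higher than $\kappa$. But each generator changes the height by at most one. So $g$ has
length at least $2^{t_k}>r$, a contradiction. \qed

\medskip

It follows that for $n\ge7$ the algebra $C^*_r(nV)$ is not exact, and that $nV$ has no amenable action on
a compact space \cite[Chapter 5]{bo}. Nor does $nV$ have finite decomposition complexity, which implies
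property A \cite{gty}. The same conclusions hold for every countable group containing $7V$.

\section{Expanders}

A finite graph $X$ has \emph{expansion} at least $h>0$ if, for every set $Z$ of at most half its vertices,
at least $h|Z|$ edges leave $Z$. An \emph{expander} is a sequence of finite graphs $X$ of growing size with
bounded degree and a common positive lower bound on expansion. It \emph{embeds weakly} in a group if there
are uniformly Lipschitz maps from these graphs to the group whose largest fibers have size $o(|X|)$.

\begin{thm}\label{noexp}
For every $n\ge1$, no expander embeds weakly in $nV$.
\end{thm}

{\it Proof:} Let $X$ have degree at most $D$ and expansion at least $h$, and let $\varphi:X\to nV$ be
Lipschitz. Then $\varphi(x)^{-1}\varphi(y)$ lies in a fixed finite set $S$ whenever $x$ and $y$ are
adjacent. In this proof, ``bounded'' means bounded in terms of $n$, $D$, $h$ and $S$. We show that $\varphi$
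takes a bounded number of values on at least half of $X$.

For a generic point $z$, the map $x\mapsto z\varphi(x)$ is a Lipschitz map to a product of $n$ trees. In each
tree choose a median, that is, a vertex such that each branch at it contains the images of at most half of $X$.
By expansion, the proportion of $X$ mapped farther than $t$ from the median decays exponentially in $t$. So
there are a bounded $r$ and a point $p_z$ of the product such that all but a proportion $h/(2(h+D))$ of $X$ is
mapped into the ball $\mathcal B_z$ of radius $r$ about $p_z$. The subgraph induced on these vertices has a
component $C_z$ with more than $|X|/2$ vertices. Otherwise expansion would give more edges leaving its
components than the remaining vertices can receive.

We claim that there are only boundedly many different sets $C_z$. Form a graph on $X\times\mathcal B_z$ by
joining $(x,p)$ to $(y,\,p\,\varphi(x)^{-1}\varphi(y))$ whenever $x$ and $y$ are adjacent and both points lie in
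$\mathcal B_z$. The pairs $(x,z\varphi(x))$ with $x\in C_z$ form a component of this graph. The ball, with the
partial action of $S$ on it, is determined up to isomorphism by prefixes of bounded length of the coordinates of
$p_z$. So only boundedly many such graphs occur. Each has at most $2|\mathcal B_z|$ components with more than
$|X|/2$ vertices. This proves the claim.

By expansion again, there is a bounded $r'$ such that at least half the vertices of $X$ lie within distance $r'$
of every $C_z$. Let $x$ and $y$ be two such vertices. For any generic $z$, join $x$ to $y$ by going to $C_z$ in at
most $r'$ steps, travelling within $C_z$, and going to $y$ in at most $r'$ steps. This path gives a word in $S$
for $\varphi(x)^{-1}\varphi(y)$ along which the point $z\varphi(x)$ moves only a bounded distance. As $z$ runs over
the generic points, so does $z\varphi(x)$. By Lemma~\ref{finite}, the element $\varphi(x)^{-1}\varphi(y)$ lies in a
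set of bounded size. So some fiber of $\varphi$ contains a fixed positive proportion of $X$. \qed

\end{document}
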